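\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\sM}{\mathscr M}
\newcommand{\sF}{\mathscr F}
\newcommand{\m}{\mathfrak m}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\ps}{{\perp\sigma}}
\newcommand{\tU}{\widetilde U}
\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\op}{Op}
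\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Orb}{Orb}

\title{Half-dimensional tori in the support of semiclassical measures for cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a semiclassical measure of the quantum cat map associated to $A\in\Sp(2n,\Z)$. We prove that if no eigenvalue of $A$ is a root of unity, then $\supp\mu$ contains a translate of a subtorus of dimension at least $n$. The bound is optimal for every $n\geq2$, and $A$ need not be irreducible, diagonalizable or hyperbolic. This extends theorems of Dyatlov--J\'ez\'equel and Kim, which use only the largest Lyapunov exponent. The proof replaces the fractal uncertainty principle by a uniqueness theorem of Holmgren type.

Among matrices whose eigenvalues generate a group of rank at most one, we also determine exactly those for which every semiclassical measure has full support. For hyperbolic $B\in\Sp(2,\Z)$, the matrix $B\oplus B^2$ has this property, while $B\oplus B^3$ and $B\oplus B^2\oplus B^4$ do not.
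\end{abstract}

\maketitle

\section{Introduction}

A basic question in quantum chaos is where eigenfunctions can concentrate in the semiclassical limit. We study it for quantum cat maps, the unitary operators that quantize the action of a matrix $A\in\Sp(2n,\Z)$ on $\T^{2n}=\R^{2n}/\Z^{2n}$. The limiting distributions of their eigenfunctions are $A$-invariant probability measures, called semiclassical measures; see Definition~\ref{def:sc}.

Kim~\cite{Kim} proved that these measures have full support if the characteristic polynomial of every power of $A$ is irreducible over $\Q$. For reducible matrices full support can fail. In that case her theorem places in the support a torus generated by one fastest expanding or contracting direction, provided that $A$ is diagonalizable on those directions. This torus may have dimension two however large $n$ is. Our goal is a sharp lower bound on the support that holds for every $A$.

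\subsection{Main results}

Let $\sigma$ be the standard symplectic form. For a subspace $L\subset\Q^{2n}$, we write $L^\ps$ for its symplectic complement and $\T_L$ for the image of $L\otimes\R$ in $\T^{2n}$. Recall that $L$ is \emph{isotropic} if $L\subset L^\ps$, \emph{coisotropic} if $L^\ps\subset L$, and \emph{symplectic} if $L\cap L^\ps=0$. Put
\[
\Orb(z)=\overline{\{A^kz:k\in\Z\}},\qquad d(z)=\max\{\dim L: z+\T_L\subset\Orb(z)\}.
\]
The function $d$ is Borel, and $\Orb(z)\subset\supp\mu$ whenever $\mu$ is invariant and $z\in\supp\mu$.

\begin{theorem}\label{thm:main}
Let $A\in\Sp(2n,\Z)$, and let $2n_0$ be the number of its eigenvalues, with multiplicity, that are roots of unity. Every semiclassical measure $\mu$ associated to $A$ satisfies
\begin{equation}\label{eq:main}
\int_{\T^{2n}}d(z)\,d\mu(z)\geq n-n_0 .
\end{equation}
Moreover:
\begin{enumerate}
\item If $n_0=0$, then $\supp\mu$ contains a translate of a subtorus of dimension at least $n$.
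\item If every power $A^k$, $k\geq1$, has irreducible characteristic polynomial, then the points with dense orbit carry at least half of the mass of $\mu$.
\end{enumerate}
\end{theorem}

These bounds are optimal. For $n\geq2$, take $A=\operatorname{diag}(B,B^{-T})$, where $B\in\mathrm{GL}(n,\Z)$ has no root of unity as an eigenvalue. The Dirac comb is then an eigenfunction, and its limit $\delta_0(x)\otimes d\xi$ is supported on an $n$-dimensional torus (see~\cite{Kel,RW}). For $n=1$, the measure $\frac12(\delta_0+dx\,d\xi)$ of~\cite{FNdB} gives equality in~\eqref{eq:main} and in~(2). Adding an identity block to these examples, with a coherent state in the new variables, gives equality for $n_0>0$.

Theorem~\ref{thm:main} follows from a more precise statement. Call $A$ \emph{reduced} if no quotient of two distinct eigenvalues is a root of unity. Every matrix has a reduced power, and a semiclassical measure for $A$ is also one for its powers. For an irreducible factor $f\in\Q[x]$ of the characteristic polynomial, set
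\[
Y_f=\ker f(A)^{2n}\subset\Q^{2n},\qquad \chi_f=\max\{\log|\lambda|:f(\lambda)=0\}.
\]

\begin{theorem}\label{thm:duality}
Let $A\in\Sp(2n,\Z)$ be reduced and let $\mu$ be a semiclassical measure associated to $A$. There is a measurable map $z\mapsto L(z)$, with values in the $A$-invariant subspaces of $\Q^{2n}$, such that
\[
z+\T_{L(z)}\subset\Orb(z)\subset\supp\mu\quad\text{for $\mu$-almost every }z,
\]
and with the following property. There are jointly distributed random subspaces $(L_\tau)_{\tau\in\R}$, each having the law of $L(z)$ under $\mu$, such that for every $\tau$ and every $f$ with $\chi_f>0$,
\begin{equation}\label{eq:duality}
L_{\tau+1/\chi_f}^\ps\cap Y_f\subset L_\tau\quad\text{almost surely.}
\end{equation}
\end{theorem}

One may think of $L_\tau$ as the space of directions in which the eigenfunction is spread out at time $\tau\log N$, where $(2\pi N)^{-1}$ is the Planck constant. Then~\eqref{eq:duality} is an uncertainty principle relating two times that differ by the Ehrenfest time of the factor $f$.

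Let $E_+$ and $E_-\subset\R^{2n}$ be the sums of the real generalized eigenspaces for the eigenvalues of largest and smallest modulus, respectively.

\begin{corollary}\label{cor:consequences}
Let $\mu$ be a semiclassical measure associated to $A\in\Sp(2n,\Z)$.
\begin{enumerate}
\item If $A$ has an eigenvalue off the unit circle, then $\supp\mu$ contains a translate of the closure of $\R v \bmod\Z^{2n}$ for some nonzero $v\in E_+\cup E_-$.
\item Let $n_0=0$, and let $Y\subset\Q^{2n}$ be $A$-invariant and not coisotropic. Then every finite union of translates of $\T_Y$ has $\mu$-measure at most $1/2$.
\item Let $n_0=0$, and suppose that all the numbers $\chi_f$ are equal. Then $\supp\mu$ contains translates of tori $\T_L$ and $\T_{L'}$ with $L^\ps\subset L'$.
\end{enumerate}
\end{corollary}

Part~(1) removes the diagonalizability hypothesis from~\cite[Theorem~1.1]{Kim}. Part~(2) strengthens~\cite[Theorem~1.3]{Kim}, where the measure is shown to be less than $1$ for hyperbolic diagonalizable $A$. The value $1/2$ is attained in~\cite[Theorem~1.4]{Kim}.

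Our last result shows that irreducibility is not necessary for full support, and that the exact condition is arithmetic.

\begin{theorem}\label{thm:classification}
Suppose that the eigenvalues of $A\in\Sp(2n,\Z)$ generate a subgroup of $\C^\times$ of rank at most one. Then all semiclassical measures associated to $A$ have full support if and only if $A$ is hyperbolic and either
\begin{enumerate}
\item $n=1$, or
\item $n=2$ and the ratio of the two positive Lyapunov exponents is a quotient of two integers of opposite parity.
\end{enumerate}
\end{theorem}

We do not obtain such a criterion for all matrices. In $\Sp(4,\Z)$, our results decide the question except when a power of $A$ splits into two rational symplectic planes with incommensurable positive Lyapunov exponents. That case remains open; see Remark~\ref{rem:four}.

\subsection{Previous results}

Quantum cat maps go back to Hannay and Berry~\cite{HB}. For $n=1$, Faure, Nonnenmacher and De Bi\`evre~\cite{FNdB} used the short periods of~\cite{BdB} to construct eigenfunctions with half of their mass on a periodic orbit. Faure and Nonnenmacher~\cite{FN} showed that one half is the maximum. Comparing a state with its evolution over an Ehrenfest time, as we do below, is an idea already present in these works.

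In higher dimensions, Kelmer~\cite{Kel} constructed semiclassical measures on coisotropic tori, and Kim~\cite{Kim} constructed one on two transversal symplectic tori. They illustrate the cases $L'=L$ and $L'=L^\ps$ of Corollary~\ref{cor:consequences}(3). Equidistribution is known for a density one set of $N$ under arithmetic conditions on $A$~\cite{KORS}. Our theorems allow every sequence of $N$.

Full support was proved on negatively curved surfaces in~\cite{DJi,DJN}, and for cat maps with $n=1$ by Schwartz~\cite{Sch}. Dyatlov and J\'ez\'equel~\cite{DJ} treated higher-dimensional matrices with a simple leading eigenvalue, and Kim~\cite{Kim} allowed several leading eigenvalues. These proofs rest on the fractal uncertainty principles of Bourgain--Dyatlov~\cite{BD} and Cohen~\cite{Cohen}. It is pointed out in~\cite{DJ} that finer information on the support must involve the slower rational factors of $A$, which are the subject of Theorem~\ref{thm:duality}.

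Rivi\`ere~\cite{Riv} proved an entropy bound to which the Lyapunov exponents larger than half of the largest one contribute. Rivi\`ere and Wolf~\cite{RW} combined it with measure rigidity to find Lebesgue components along invariant subtori, with weights obeying inequalities similar to~\eqref{eq:main}. Their results concern joint eigenfunctions of a higher rank action, while we assume no additional symmetry.

Our analytic input, Lemma~\ref{lem:holmgren}, is a single-scale form of the microlocal Holmgren theorem and of Kashiwara's watermelon theorem. Its proof follows the subharmonicity argument of Sj\"ostrand~\cite{Sj}; see also~\cite{Hor}. A related enlargement of balls appears in the recent proof of Cohen's theorem by Badalucco and Franchi~\cite{BF}. We also use Bony's lemma on exterior normals~\cite{Bony}, and idempotent limits as in IP ergodic theory~\cite{FK,Ber}.

\subsection{Proof outline}

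We first pass to the limit $N\to\infty$. The observables at two logarithmically separated times become two commutative algebras, whose generators commute up to a bicharacter $\beta$. At the Ehrenfest time of a factor $f$, the restriction of $\beta$ to $Y_f$ is explicit, and it tends to $1$ under the dynamics in one direction of time. On the faster factors we know nothing about $\beta$. We cannot discard those factors, since a torus in a projection of $\supp\mu$ need not lift to a torus in $\supp\mu$.

The key Lemma~\ref{lem:key} therefore allows an arbitrary $\beta$. We take the limit $\beta_*$ of the orbit of $\beta$ along an idempotent ultrafilter, and we decompose $\mu$ into the associated conditional measures. Each algebra acts on the conditional measures of the other by translations, which are given by $\beta_*$. After recentering these measures, we are left with the bicharacter $\beta/\beta_*$, whose orbit comes arbitrarily close to $1$. Its distance from $1$ serves as a new semiclassical parameter. Holmgren's argument then turns an exterior normal to one support into a direction of invariance of the other.

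For Theorem~\ref{thm:classification}, we read~\eqref{eq:duality} as a constraint on a coloring of time by the factors in which the state is localized. A parity obstruction gives full support. When a suitable coloring exists, we realize it by eigenfunctions, taking $N$ to be twice a quotient of two Lucas numbers.

\subsection{Structure of the paper}
\begin{itemize}
\item In \S\ref{s:prelim}, we fix notation, define $L(z)$, and prove the uncertainty principle.
\item In \S\ref{s:reduction}, we deduce Theorems~\ref{thm:main} and~\ref{thm:duality} and Corollary~\ref{cor:consequences} from Lemma~\ref{lem:key}.
\item In \S\ref{s:key}, we prove Lemma~\ref{lem:key}.
\item In \S\ref{s:classification}, we prove Theorem~\ref{thm:classification}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Semiclassical quantization}

We use the conventions of~\cite[\S2.2]{DJ} and~\cite[\S2.1]{Kim}. For $N\geq1$ and $\theta\in\T^{2n}$ satisfying the quantization condition of those papers, one has a Hilbert space $\cH_N(\theta)$ of dimension $N^n$, a quantization $\op_{N,\theta}(a)$ of each $a\in C^\infty(\T^{2n})$, and a unitary operator $M_{N,\theta}$ quantizing $A$. Write
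\[
e(s)=e^{2\pi is},\qquad e_k(z)=e(\sigma(k,z)),\qquad W_N(k)=\op_{N,\theta}(e_k)\qquad(k\in\Z^{2n}).
\]
The operators $W_N(k)$ are unitary and satisfy
\begin{equation}\label{eq:weyl}
W_N(k)W_N(l)=e\Big(\frac{\sigma(k,l)}{2N}\Big)W_N(k+l),\qquad
M_{N,\theta}W_N(k)M_{N,\theta}^{-1}=W_N(Ak).
\end{equation}
If $N$ is even, then $\theta=0$ is admissible, and for this choice $W_N(Nk)=I$ for all $k\in\Z^{2n}$.

\begin{definition}\label{def:sc}
A measure $\mu$ is a \emph{semiclassical measure} associated to $A$ if there are normalized eigenfunctions $u_i$ of $M_{N_i,\theta_i}$, with $N_i\to\infty$, such that
\[
\langle\op_{N_i,\theta_i}(a)u_i,u_i\rangle\to\int a\,d\mu\quad\text{for all }a\in C^\infty(\T^{2n}).
\]
\end{definition}

Every sequence of normalized eigenfunctions with $N_i\to\infty$ has a subsequence converging in this sense, and the limit is an $A$-invariant probability measure.

\subsection{Rational subspaces}

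If $m$ is divisible by the orders of all roots of unity that are quotients of eigenvalues, then $A^m$ is reduced. Suppose that $A$ is reduced and $m\geq1$. The map $\lambda\mapsto\lambda^m$ is injective on the spectrum and has nonzero derivative there. By Hermite interpolation, $A$ is a polynomial in $A^m$. Hence \emph{every $A^m$-invariant subspace is $A$-invariant}.

If $L\subset\Q^{2n}$ is invariant, then so is $L^\ps$, and $L=\bigoplus_f(L\cap Y_f)$. By Kronecker's theorem, $\chi_f>0$ unless the roots of $f$ are roots of unity. Thus the spaces $Y_f$ with $\chi_f>0$ have total dimension $2n-2n_0$.

\subsection{Conditional measures}\label{ss:conditional}

Fix an idempotent ultrafilter $p$ on the positive integers; see~\cite{Ber} for its existence. It is nonprincipal, and every sequence in a compact Hausdorff space satisfies
\begin{equation}\label{eq:idempotent}
\lim_{j\to p}\lim_{i\to p}x_{i+j}=\lim_{j\to p}x_j .
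\end{equation}
All limits of operators along $p$ are taken in the weak operator topology. If $M$ is unitary, then $\lim_{j\to p}M^j$ is an idempotent contraction by~\eqref{eq:idempotent}. It is therefore an orthogonal projection, and taking adjoints shows that it equals $\lim_{j\to p}M^{-j}$.

Let $\mu$ be an $A$-invariant probability measure, and set $\sE g=\lim_{j\to p}g\circ A^{\pm j}$ on $L^2(\mu)$. This orthogonal projection preserves positivity and constants, so it is the conditional expectation onto a $\sigma$-algebra $\mathcal B$. All invariant sets belong to $\mathcal B$. Let $\m_z$ be the conditional measures of $\mu$ with respect to $\mathcal B$, so that $\sE g(z)=\int g\,d\m_z$. Since $\sE$ commutes with composition by $A$, we have $\m_{Az}=A_*\m_z$ almost everywhere.

Let $\sM$ be the compact metrizable space of probability measures on $\T^{2n}$. For $\m\in\sM$, write $\widehat\m(k)=\int e_k\,d\m$, and let $\m+y$ be the translate of $\m$ by $y$. Define
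\[
H(\m)=\{y\in\T^{2n}:\supp\m+y=\supp\m\},
\]
and let $L(\m)\subset\Q^{2n}$ be the subspace for which $\T_{L(\m)}$ is the identity component of $H(\m)$. The torus has countably many closed subgroups, and $\m\mapsto\supp\m$ is Borel for the Hausdorff metric. Hence $H$ and $L$ are Borel functions on $\sM$. Both are unchanged by translation of $\m$. We set
\[
L(z)=L(\m_z).
\]

\begin{lemma}\label{lem:L}
For $\mu$-almost every $z$,
\[
z\in\supp\m_z,\qquad z+\T_{L(z)}\subset\supp\m_z\subset\Orb(z)\subset\supp\mu .
\]
If $A$ is reduced, then $L(z)$ is $A$-invariant for almost every $z$.
\end{lemma}

\begin{proof}
Let $O$ range over a countable base of open sets. The set $\{z:\m_z(O)=0\}$ lies in $\mathcal B$, so it meets $O$ in a null set. Thus $z\in\supp\m_z$ almost everywhere, and then $z+\T_{L(z)}\subset\supp\m_z$. The set of points whose orbit misses $O$ is invariant and disjoint from $O$. It lies in $\mathcal B$, so $\m_z(O)=0$ for almost every $z$ in it. This gives $\supp\m_z\subset\Orb(z)$.

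Finally, $L(Az)=AL(z)$. If a value $L$ has positive probability, then all the spaces $A^jL$ have that same probability. Hence $L$ is invariant under a power of $A$, and so under $A$ when $A$ is reduced.
\end{proof}

\subsection{An uncertainty principle}

In this subsection we work on $\T^d=\R^d/\Z^d$ with $d\geq1$. Let $K\subset\T^d$ be closed and nonempty, with lift $\widetilde K\subset\R^d$. A unit vector $\nu$ is an \emph{exterior normal} to $K$ at $x_0\in\widetilde K$ if, for some $r\in(0,1]$, the open ball $B(x_0+r\nu,r)$ is disjoint from $\widetilde K$.

\begin{lemma}[Bony]\label{lem:bony}
If no nonzero translation of $\T^d$ preserves $K$, then the exterior normals to $K$ span $\R^d$.
\end{lemma}

\begin{proof}
Let $v$ be orthogonal to all exterior normals, and put $g(x)=\dist(x,\widetilde K)^2$. If $x_0\in\widetilde K$ is nearest to $x$, then $x-x_0$ is zero or a multiple of an exterior normal. Thus $g(x+tv)\leq g(x)+t^2|v|^2$ for all $x$ and $t$. By symmetry, $|g(x+tv)-g(x)|\leq t^2|v|^2$. So $g$ is constant along $v$, which gives $K+\R v=K$ and hence $v=0$.
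\end{proof}

\begin{lemma}\label{lem:holmgren}
Let $\nu$ be an exterior normal to $K$ at $x_0$, and let $s\in\R$ and $\delta>0$. There is $\varepsilon>0$ with the following property. For $0<h\leq1$, let $\mathscr R_h$ be the set of complex measures $\rho$ on $\T^d$ that have total variation at most $1$, are supported in the closed $\varepsilon$-neighborhood of $K$, and satisfy
\begin{equation}\label{eq:gap}
\int e(k\cdot x)\,d\rho(x)=0\quad\text{for all $k\in\Z^d$ with }|hk-s\nu|<\delta .
\end{equation}
Then for every continuous $\psi$ supported in $B(x_0,\varepsilon)$,
\[
\sup_{\rho\in\mathscr R_h}\Big|\int\psi\,d\rho\Big|\to0\quad\text{as }h\to0 .
\]
\end{lemma}

\begin{proof}
1. We may assume that $x_0=0$. Lift $\rho\in\mathscr R_h$ to a periodic measure on $\R^d$. For $|y|\leq\varepsilon$, define an entire function of $w=a+ib$ by
\[
\Psi(w)=\int_{\R^d}\exp\Big(\frac\pi h\big(2w\,\nu\cdot(x-y)-|x-y|^2\big)\Big)\,d\rho(x).
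\]
Below, $C$ depends only on $d$. Poisson summation gives
\[
|\Psi(w)|\leq e^{\pi a^2/h}\,h^{d/2}\sum_{k\in\Z^d}e^{-\pi|hk-b\nu|^2/h}\,\Big|\int_{\T^d}e(k\cdot x)\,d\rho\Big| .
\]
We have $h^{d/2}\sum_ke^{-\pi|hk-b\nu|^2/(2h)}\leq C$. When $|b-s|\leq\delta/2$, only the terms with $|hk-b\nu|\geq\delta/2$ survive, by~\eqref{eq:gap}. Therefore
\begin{equation}\label{eq:psi1}
|\Psi(w)|\leq Ce^{\pi a^2/h}\ \text{ for all }w,\qquad
|\Psi(w)|\leq Ce^{\pi(a^2-\delta^2/8)/h}\ \text{ if }|b-s|\leq\delta/2 .
\end{equation}

2. Let $0\leq a\leq r$, where $r$ is the radius of the exterior ball, and put $a'=\max(a-2\varepsilon,0)\leq1$. Since $\dist(a\nu,\widetilde K)\geq a$, we have $|x-y-a\nu|\geq a'$ on $\supp\rho$. The integrand defining $\Psi$ has modulus $\exp(\pi(a^2-|x-y-a\nu|^2)/h)$. Hence
\begin{equation}\label{eq:psi2}
|\Psi(w)|\leq e^{\pi a^2/h}e^{-\pi a'^2(1/h-1)}\int_{\R^d} e^{-\pi|x-y-a\nu|^2}\,d|\rho|(x)\leq Ce^{4\pi\varepsilon/h}.
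\end{equation}

3. Let $0<\eta\leq r$. By~\eqref{eq:psi1} and~\eqref{eq:psi2}, the subharmonic function $\frac h\pi\log(|\Psi|/C)$ is at most $\eta^2+4\varepsilon$ on the strip $-\eta\leq a\leq r$. It is at most $\eta^2-\delta^2/8$ on the boundary segment $a=-\eta$, $|b-s|\leq\delta/2$. With $R=r+\eta$, the harmonic measure of this segment seen from $0$ is
\[
\frac1{2R}\int_{s-\delta/2}^{s+\delta/2}\frac{\sin(\pi\eta/R)}{\cosh(\pi b/R)-\cos(\pi\eta/R)}\,db\geq c\eta ,
\]
where $c>0$ depends only on $r$, $s$ and $\delta$. It follows that
\[
\frac h\pi\log\frac{|\Psi(0)|}C\leq\eta^2+4\varepsilon-\frac{c\eta\delta^2}8 .
\]
Choose first $\eta$ and then $\varepsilon<1/2$ so small that the right-hand side is negative.

4. Let $g_h$ be the periodization of $h^{-d/2}e^{-\pi|x|^2/h}$. Then $(g_h*\rho)(y)=h^{-d/2}\Psi(0)$, which is exponentially small in $1/h$, uniformly for $|y|\leq\varepsilon$ and $\rho\in\mathscr R_h$. Since
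\[
\Big|\int\psi\,d\rho-\int\psi\,(g_h*\rho)\,dy\Big|\leq\|\psi-g_h*\psi\|_\infty\to0,
\]
the lemma follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:duality} up to a key lemma}\label{s:reduction}

\subsection{Weyl pairs}

Fix an $A$-invariant probability measure $\mu$.

\begin{definition}
A \emph{Weyl pair} over $\mu$ consists of two unitary representations $U,V$ of $\Z^{2n}$ on a Hilbert space $\cH$, a unitary operator $M$, and a unit vector $u$ with $Mu=u$, such that
\begin{gather*}
MU(k)M^{-1}=U(Ak),\qquad MV(k)M^{-1}=V(Ak),\\
\langle U(k)u,u\rangle=\langle V(k)u,u\rangle=\widehat\mu(k),\qquad U(k)V(l)=\beta(k,l)V(l)U(k)
\end{gather*}
for all $k,l$ and some scalars $\beta(k,l)$.
\end{definition}

The function $\beta$ is automatically a bicharacter with $\beta(Ak,Al)=\beta(k,l)$. The same is true of
\[
\beta_*(k,l)=\lim_{j\to p}\beta(A^jk,l),
\]
and~\eqref{eq:idempotent} gives
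\begin{equation}\label{eq:recurrent}
\lim_{j\to p}\beta_*(A^jk,l)=\beta_*(k,l).
\end{equation}

Define $F_U^\pm(k)=\lim_{j\to p}U(A^{\pm j}k)$. These operators lie in the abelian von Neumann algebra generated by $U$. For either sign, they form a positive definite function of $k$, equal to $I$ at $k=0$. By Bochner's theorem, each character of the $C^*$-algebra they generate has the form $F_U^\pm(k)\mapsto\widehat\m(k)$ for a unique $\m\in\sM$. The spectral theorem therefore gives a projection-valued measure $\sP_U^\pm$ on $\sM$ with
\[
F_U^\pm(k)=\int_\sM\widehat\m(k)\,d\sP_U^\pm(\m).
\]
For a bounded Borel function $\varphi$ on $\sM$, we write $\sP_U^\pm[\varphi]=\int\varphi\,d\sP_U^\pm$.

We identify the closed span $\cH_U$ of the vectors $U(k)u$ with $L^2(\mu)$ through $U(k)u\mapsto e_k$. On this space $M$ acts by composition with $A^{-1}$, so the projection $\Pi=\lim_{j\to p}M^{\pm j}$ acts as $\sE$. We use the same notation with $V$ in place of $U$, and the next lemma holds with the roles of $U$ and $V$ exchanged.

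\begin{lemma}\label{lem:spectral}
For either sign and every bounded Borel function $\varphi$ on $\sM$:
\begin{enumerate}
\item On $\cH_U$, the operator $\sP_U^\pm[\varphi]$ is multiplication by $\varphi(\m_z)$.
\item If a bounded operator $X$ and a point $y\in\T^{2n}$ satisfy $XF_U^\pm(k)=e_k(y)F_U^\pm(k)X$ for all $k$, then $X\,\sP_U^\pm[\varphi]=\sP_U^\pm[\varphi(\cdot+y)]\,X$.
\item If $\varphi$ is translation invariant, then $\sP_U^\pm[\varphi]$ is central in the von Neumann algebra generated by $U$ and $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\cH_U$, the operator $F_U^\pm(k)$ is multiplication by $\sE e_k(z)=\widehat{\m_z}(k)$. So (1) holds for the functions $\varphi(\m)=\widehat\m(k)$, and (2) holds for them by hypothesis. Both statements extend to polynomials in these functions, then to $C(\sM)$ by the Stone--Weierstrass theorem, and then to bounded Borel functions.

For (3), let $j\to p$ in the commutation relation between $V(l)$ and $U(A^{\pm j}k)$. This shows that $V(l)$ commutes with $F_U^\pm(k)$ up to a character of $k$. Every such character has the form $e_k(y)$, so (2) applies with $X=V(l)$.
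\end{proof}

For $L\subset\Q^{2n}$, let $\sP_U^\pm(L)$ be the projection attached to the set $\{\m:L(\m)=L\}$. By Lemma~\ref{lem:spectral}, it is central, and the vector $\sP_U^\pm(L)u$ does not depend on the sign. The following key lemma is proved in \S\ref{s:key}.

\begin{lemma}\label{lem:key}
Let $L_1,L_2\subset\Q^{2n}$ be $A$-invariant subspaces with $\sP_U^+(L_1)\sP_V^-(L_2)u\neq0$. Then there is an integer $q\geq1$ such that
\[
\beta(k,l)^q=\beta_*(k,l)^q\quad\text{for all }k\in L_1^\ps\cap\Z^{2n},\ l\in L_2^\ps\cap\Z^{2n}.
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:duality}}

The map $L(z)$ was constructed in Lemma~\ref{lem:L}. It remains to construct $(L_\tau)$ and prove~\eqref{eq:duality}.

1. Let $u_i$ be as in Definition~\ref{def:sc}. Multiply $M_{N_i,\theta_i}$ by a constant so that it fixes $u_i$. Choose a nonprincipal ultrafilter on the indices $i$; all limits in $i$ below are taken along it. Let $\cH$ be the Hilbert space ultraproduct of the spaces $\cH_{N_i}(\theta_i)$. Thus vectors are bounded sequences $(v_i)$, modulo those of norm zero for the inner product $\lim_i\langle v_i,v_i'\rangle$. Put
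\[
u=(u_i),\qquad M=(M_{N_i,\theta_i}),\qquad U_\tau(k)=\big(W_{N_i}(A^{\lfloor\tau\log N_i\rfloor}k)\big).
\]
By~\eqref{eq:weyl}, each $U_\tau$ is a unitary representation of $\Z^{2n}$ with $MU_\tau(k)M^{-1}=U_\tau(Ak)$. Since $u_i$ is an eigenfunction, $\langle U_\tau(k)u,u\rangle=\widehat\mu(k)$. So each $(U_\tau,U_{\tau'})$ is a Weyl pair over $\mu$, with
\begin{equation}\label{eq:beta}
\beta(k,l)=\lim_ie\Big(\frac{\sigma(k,A^{T_i}l)}{N_i}\Big),\qquad T_i=\lfloor\tau'\log N_i\rfloor-\lfloor\tau\log N_i\rfloor .
\end{equation}

By Lemma~\ref{lem:spectral}(3), the projections $\sP_{U_\tau}^+(L)$ commute for all $\tau$ and $L$. For fixed $\tau$ they are mutually orthogonal and sum to $I$. Kolmogorov's extension theorem gives random subspaces $(L_\tau)$ with
\[
\mathbb P(L_{\tau_1}=L_1',\dots,L_{\tau_r}=L_r')=\big\|\sP_{U_{\tau_1}}^+(L_1')\cdots\sP_{U_{\tau_r}}^+(L_r')u\big\|^2 .
\]
By Lemma~\ref{lem:spectral}(1), each $L_\tau$ has the law of $L(z)$.

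2. Fix $\tau$ and $f$ with $\chi=\chi_f>0$, and let $\tau'=\tau+1/\chi$. Suppose that $(L_\tau,L_{\tau'})$ takes a value $(L,L')$ with positive probability. Then $L$ and $L'$ are invariant, and Lemma~\ref{lem:key} applies to them for the pair $(U_\tau,U_{\tau'})$. Assume, for contradiction, that $Y=(L')^\ps\cap Y_f$ is not contained in $L$.

Let $r\geq0$ be the largest integer with $f(A)^rY\not\subset L$. Choose integer vectors $l\in f(A)^rY$ and $k\in L^\ps$ with $\sigma(k,l)\neq0$. Since $f(A)l\in L$, the nonzero rational sequence $\sigma(k,A^tl)$ satisfies the linear recurrence with characteristic polynomial $f$. Hence
\[
\sigma(k,A^tl)=\sum_{f(\lambda)=0}c_\lambda\lambda^t .
\]
The Galois group of $f$ permutes the coefficients $c_\lambda$ transitively, so none of them vanishes.

3. We have $T_i=\chi^{-1}\log N_i+O(1)$. Thus $\lim_i\lambda^{T_i}/N_i$ is finite for every root $\lambda$ of $f$, and it is nonzero exactly when $|\lambda|=e^\chi$. By~\eqref{eq:beta},
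\[
\beta(A^jk,l)=e(\alpha_j),\qquad\alpha_j=\sum_{\substack{f(\lambda)=0\\|\lambda|=e^\chi}}c_\lambda'\lambda^{-j}\in\R,\qquad c_\lambda'\neq0 .
\]
As $\alpha_j\to0$ when $j\to+\infty$, we have $\beta_*(A^jk,l)=1$ for every $j$. Lemma~\ref{lem:key} now gives $q\alpha_j\in\Z$ for every $j$. So $\alpha_j=0$ for all large $j$. By the Vandermonde determinant this forces all the $c'_\lambda$ to vanish, a contradiction. This proves~\eqref{eq:duality}.\qed

\begin{remark}
Only times of order $\log N$ were used. Hence Theorems~\ref{thm:main} and~\ref{thm:duality} also hold for limits of normalized quasimodes with $\|(M_{N,\theta}-\zeta_N)u\|=o(1/\log N)$, $|\zeta_N|=1$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}

Passing to a power of $A$ leaves $n_0$ unchanged and can only shrink orbits. So we may assume that $A$ is reduced. Taking expected dimensions in~\eqref{eq:duality} gives
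\begin{equation}\label{eq:factor}
\int\dim(L(z)\cap Y_f)\,d\mu\geq\int\dim(L(z)^\ps\cap Y_f)\,d\mu\qquad(\chi_f>0).
\end{equation}
We sum over these $f$ and use $\dim L^\ps=2n-\dim L$. This yields
\[
\int\dim L(z)\,d\mu\geq\int\dim L(z)^\ps\,d\mu-2n_0=2n-2n_0-\int\dim L(z)\,d\mu .
\]
Since $d(z)\geq\dim L(z)$ almost everywhere, \eqref{eq:main} and~(1) follow. Under the hypothesis of~(2), we have $n_0=0$, and the only invariant subspaces are $0$ and $\Q^{2n}$. Hence $L(z)=\Q^{2n}$ with probability at least $1/2$.\qed

\subsection{Proof of Corollary~\ref{cor:consequences}}

Again we may assume that $A$ is reduced. Almost surely, $\supp\mu$ contains a translate of $\T_{L_\tau}$ for any given $\tau$.

(1) Choose $f$ with $\chi_f$ maximal, and put $L=L_0$, $L'=L_{1/\chi_f}$. If $(L')^\ps\cap Y_f\neq0$, then $L\cap Y_f\neq0$ by~\eqref{eq:duality}. Every root of $f$ is then an eigenvalue of $A|_L$, so $L\otimes\R$ meets $E_+$ nontrivially. Otherwise, every root of $f$ is an eigenvalue of $A$ on $\Q^{2n}/(L')^\ps$. This space is dual to $L'$, so $L'\otimes\R$ meets $E_-$ nontrivially.

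(2) A translate of $\T_Y$ with positive measure has only finitely many images under the powers of $A$. So for almost every $z$ in such a translate, $\Orb(z)$ lies in finitely many translates of $\T_Y$, and $L(z)\subset Y$. Since $Y^\ps\not\subset Y$, there is a factor $f$ with $Y^\ps\cap Y_f\not\subset Y$. By~\eqref{eq:duality}, the events $L_0\subset Y$ and $L_{1/\chi_f}\subset Y$ are almost surely disjoint. They have equal probability, which is therefore at most $1/2$.

(3) If $\chi$ is the common value of the $\chi_f$, then summing~\eqref{eq:duality} over $f$ gives $L_{1/\chi}^\ps\subset L_0$.\qed

\section{Proof of Lemma~\ref{lem:key}}\label{s:key}

Throughout this section we abbreviate
\[
F=F_U^+,\qquad G=F_V^-,\qquad\sP_1=\sP_U^+,\qquad\sP_2=\sP_V^- .
\]
All operators built below from $U$ and $V$ lie in the von Neumann algebra that $U$ and $V$ generate, and ``central'' refers to this algebra.

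\subsection{Recentering}

There are countably many closed subgroups of $\T^{2n}$. So we can choose closed subgroups $H_i$, with identity components $\T_{L_i}$, such that the sets $\sM_i=\{\m:H(\m)=H_i\}$ satisfy
\begin{equation}\label{eq:nonzero}
\sP_1(\sM_1)\sP_2(\sM_2)u\neq0 .
\end{equation}
Let $X_i=\T^{2n}/H_i$, and write $\bar z$ for the image of $z$ in $X_i$. The dual group $\Gamma_i=\{k:e_k|_{H_i}=1\}$ has finite index in $L_i^\ps\cap\Z^{2n}$. If $\Gamma_1$ or $\Gamma_2$ is zero, there is nothing to prove. Otherwise we choose bases to identify $\Gamma_i$ with $\Z^{d_i}$ and $X_i$ with $\T^{d_i}$, so that $e_k(x)=e(k\cdot x)$ for $k\in\Gamma_i$ and $x\in X_i$.

The group $X_i$ acts continuously on the compact metric space $\mathscr K_i$ of its nonempty closed subsets. The orbits are closed and the saturation of an open set is open. Hence there is a Borel choice of one representative in each orbit~\cite[Theorem~12.16]{Kec}. For $\m\in\sM_i$, the image of $\supp\m$ in $X_i$ has trivial stabilizer. It can therefore be written uniquely as $K_i(\m)+c_i(\m)$, where $K_i(\m)$ is the chosen representative and $c_i(\m)\in X_i$. The maps $K_i$ and $c_i$ are Borel, and
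\begin{equation}\label{eq:center}
K_i(\m+y)=K_i(\m),\qquad c_i(\m+y)=c_i(\m)+\bar y .
\end{equation}

For $k\in\Gamma_1$ and $l\in\Gamma_2$, define
\begin{align*}
Z_1(k)&=\int_{\sM_1}e_k(c_1(\m))\,d\sP_1(\m),&\tU(k)&=U(k)Z_1(-k),\\
Z_2(l)&=\int_{\sM_2}e_l(c_2(\m))\,d\sP_2(\m),&\tV(l)&=V(l)Z_2(-l).
\end{align*}
Then $\tU$ is a unitary representation of $\Gamma_1$ on the range of $\sP_1(\sM_1)$, extended by zero. For $\varphi\in C(X_1)$, let $\varphi(\tU)$ be the associated functional calculus, so that $e_k(\tU)=\tU(k)$. On $\cH_U=L^2(\mu)$,
\begin{equation}\label{eq:model}
\varphi(\tU)\ \text{ is multiplication by }\ \mathbf 1_{\sM_1}(\m_z)\,\varphi\big(\bar z-c_1(\m_z)\big).
\end{equation}
By Lemma~\ref{lem:L}, the argument of $\varphi$ here lies in $K_1(\m_z)$ for almost every $z$ with $\m_z\in\sM_1$. The same statements hold for $\tV$.

\begin{lemma}\label{lem:cancel}
For $j\geq1$, let $\tV_j(l)=M^{-j}\tV(l)M^j$. Then for $k\in\Gamma_1$ and $l\in\Gamma_2$,
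\[
\tU(k)\tV_j(l)=\gamma_j(k,l)\,\tV_j(l)\tU(k),\qquad\gamma_j(k,l)=\frac{\beta(A^jk,l)}{\beta_*(A^jk,l)} .
\]
\end{lemma}

\begin{proof}
Consider first $j=0$. By~\eqref{eq:center} and Lemma~\ref{lem:spectral}(2), if an operator commutes with every $F(k)$ up to a character of $k$, then it commutes with $Z_1(k)$ up to the same character. Likewise for $G$ and $Z_2$. Since $\beta(k,A^{-i}l)=\beta(A^ik,l)$, the definitions of $F$ and $G$ give, for all $k,l\in\Z^{2n}$,
\[
F(k)V(l)=\beta_*(k,l)V(l)F(k),\qquad U(k)G(l)=\beta_*(k,l)G(l)U(k).
\]
Consequently
\begin{equation}\label{eq:Z}
Z_1(k)V(l)=\beta_*(k,l)V(l)Z_1(k),\qquad U(k)Z_2(l)=\beta_*(k,l)Z_2(l)U(k).
\end{equation}
The first relation holds for all $l\in\Z^{2n}$. Replace $l$ in it by $A^{-i}l$ and let $i\to p$. By~\eqref{eq:recurrent} we get $Z_1(k)G(l)=\beta_*(k,l)G(l)Z_1(k)$, and hence
\[
Z_1(k)Z_2(l)=\beta_*(k,l)Z_2(l)Z_1(k).
\]
Together with~\eqref{eq:Z}, this shows that $\tU(k)$ and $\tV(l)$ commute up to the factor
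\[
\beta(k,l)\,\beta_*(k,-l)\,\beta_*(-k,l)\,\beta_*(-k,-l)=\beta(k,l)/\beta_*(k,l).
\]

For general $j$, apply this computation to the Weyl pair $(U,M^{-j}VM^j)$. Its bicharacter is $\beta(A^jk,l)$, with limit $\beta_*(A^jk,l)$, and its recentered second representation is $\tV_j$.
\end{proof}

Write $\gamma_j(k,l)=e(l\cdot D_jk)$, where $D_j$ is a real $d_2\times d_1$ matrix with entries in $[-1/2,1/2)$. If $D_j=0$ for some $j$, then $\beta=\beta_*$ on $A^j\Gamma_1\times\Gamma_2$. As $L_1$ is invariant, $A^j\Gamma_1$ has finite index in $L_1^\ps\cap\Z^{2n}$, and Lemma~\ref{lem:key} follows.

We therefore assume that the operator norms $h_j=\|D_j\|$ are all positive, and we derive a contradiction. By~\eqref{eq:recurrent}, $\gamma_j\to1$ along $p$. Thus
\[
\lim_{j\to p}h_j=0,\qquad D:=\lim_{j\to p}D_j/h_j\neq0 .
\]
Lemma~\ref{lem:cancel} also gives, first for characters and then for all $\varphi\in C(X_2)$,
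\begin{equation}\label{eq:shift}
\varphi(\tV_j)\,\tU(k)=\tU(k)\,\varphi(\cdot-D_jk)(\tV_j).
\end{equation}

\subsection{Choice of cutoffs}

By~\eqref{eq:center} and Lemma~\ref{lem:spectral}(3), the images of $\sP_i|_{\sM_i}$ under the maps $K_i$ are commuting projection-valued measures on $\mathscr K_1$ and $\mathscr K_2$. Their joint spectral measure in the state $u$ is nonzero by~\eqref{eq:nonzero}. It is carried by pairs of sets with trivial stabilizers. Fix one such pair $(\Omega_1,\Omega_2)$ in its topological support.

By Lemma~\ref{lem:bony}, the set $\Omega_1$ has an exterior normal $\nu$, at some point $x_1$, with $D\nu\neq0$. The set $\Omega_2$ is not invariant under the line $\R D\nu$. So there are $x_2\in\Omega_2$, $s\in\R$ and $\delta>0$ with
\begin{equation}\label{eq:hole}
\dist(x_2+sD\nu,\Omega_2)>4\delta .
\end{equation}
Let $\varepsilon$ be given by Lemma~\ref{lem:holmgren} for $\Omega_1,x_1,\nu,s,\delta$. Put $\varepsilon_1=\varepsilon$ and $\varepsilon_2=\delta$. For $i=1,2$, choose a continuous function $\psi_i:X_i\to[0,1]$ that is supported in $B(x_i,\varepsilon_i)$ and positive on $B(x_i,\varepsilon_i/2)$. With $d_{\mathrm H}$ the Hausdorff distance, define
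\[
\sF_i=\{\m\in\sM_i:d_{\mathrm H}(K_i(\m),\Omega_i)<\varepsilon_i/2\},\qquad R_i=\sP_i(\sF_i).
\]
The projections $R_1$ and $R_2$ are central, and $R_1R_2u\neq0$ by the choice of $(\Omega_1,\Omega_2)$. Finally, set
\[
\xi_1=\psi_1(\tU)R_1u,\qquad\xi_2=\psi_2(\tV)R_2u .
\]
We evaluate $\lim_{j\to p}\langle\xi_1,M^{-j}\xi_2\rangle$ in two ways.

\subsection{The limit is zero}

Define complex measures $\rho_j$ on $X_1$ by
\[
\int\varphi\,d\rho_j=\langle\varphi(\tU)R_1u,M^{-j}\xi_2\rangle .
\]
They have total variation at most $1$. By~\eqref{eq:model}, they are supported in the closed $\varepsilon$-neighborhood of $\Omega_1$.

We have $M^{-j}\xi_2=\psi_2(\tV_j)R_{2,j}u$, where $R_{2,j}=M^{-j}R_2M^j$ is again central. Using~\eqref{eq:shift} and the centrality of $R_1$ and $R_{2,j}$, we find
\begin{align*}
\int e_k\,d\rho_j&=\langle R_{2,j}\,\psi_2(\tV_j)\,\tU(k)R_1u,u\rangle\\
&=\langle\tU(k)R_1M^{-j}\,\psi_2(\cdot-D_jk)(\tV)R_2u,u\rangle .
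\end{align*}
The set of $j$ with $h_j\leq1$ and $|s|\,\|D_j/h_j-D\|<\delta$ belongs to $p$. Take such a $j$, and let $|h_jk-s\nu|<\delta$. Then $|D_jk-sD\nu|<2\delta$, so $\psi_2(\cdot-D_jk)$ is supported in $B(x_2+sD\nu,3\delta)$. By~\eqref{eq:hole}, it vanishes on $K_2(\m)$ for every $\m\in\sF_2$. The analogue of~\eqref{eq:model} for $\tV$ gives $\psi_2(\cdot-D_jk)(\tV)R_2u=0$.

Thus $\rho_j$ satisfies~\eqref{eq:gap} with $h=h_j$. By Lemma~\ref{lem:holmgren},
\begin{equation}\label{eq:zero}
\lim_{j\to p}\langle\xi_1,M^{-j}\xi_2\rangle=\lim_{j\to p}\int\psi_1\,d\rho_j=0 .
\end{equation}

\subsection{The limit is positive}

The same limit equals $\langle\xi_1,\Pi\xi_2\rangle=\langle\Pi\xi_1,\Pi\xi_2\rangle$. We have $\xi_1\in\cH_U$ and $\xi_2\in\cH_V$, and on each of these spaces $\Pi$ is the conditional expectation $\sE$. The map $z\mapsto\m_z$ is $\mathcal B$-measurable. Hence~\eqref{eq:model} gives
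\[
\Pi\xi_i=\sP_i[g_i]u,\qquad g_i(\m)=\mathbf 1_{\sF_i}(\m)\int\psi_i\big(\bar x-c_i(\m)\big)\,d\m(x).
\]
By~\eqref{eq:center}, the functions $g_i$ are translation invariant. If $\m\in\sF_i$, then the image of $\m$ under $x\mapsto\bar x-c_i(\m)$ has support $K_i(\m)$, which meets $B(x_i,\varepsilon_i/2)$. So $g_i>0$ on $\sF_i$.

It follows that $\sP_1[g_1]$ and $\sP_2[g_2]$ are commuting nonnegative operators with support projections $R_1$ and $R_2$. Since $R_1R_2u\neq0$,
\[
\langle\Pi\xi_1,\Pi\xi_2\rangle=\langle\sP_1[g_1]\sP_2[g_2]u,u\rangle>0 .
\]
This contradicts~\eqref{eq:zero} and proves Lemma~\ref{lem:key}.\qed

\section{Proof of Theorem~\ref{thm:classification}}\label{s:classification}

\subsection{Reducible matrices with full support}

The following statement holds in any dimension.

\begin{proposition}\label{prop:parity}
Let $A$ be reduced, with characteristic polynomial $f_1f_2$, where $f_1,f_2$ are distinct irreducible polynomials. Suppose that $Y_{f_1}$ and $Y_{f_2}$ are symplectic, that $\chi_{f_1},\chi_{f_2}>0$, and that $\chi_{f_1}/\chi_{f_2}$ is a quotient of two integers of opposite parity. Then every semiclassical measure gives positive mass to the points with dense orbit, and so has full support.
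\end{proposition}

\begin{proof}
Write $Y_i=Y_{f_i}$ and $1/\chi_{f_i}=b_i\tau_0$, with positive integers $b_1,b_2$ of opposite parity. The invariant subspaces are $0$, $Y_1$, $Y_2$ and $\Q^{2n}$. Suppose that $L(z)\neq\Q^{2n}$ almost everywhere. Fix a realization in which, for all $j\in\Z$, the space $L_{j\tau_0}$ is invariant and proper and~\eqref{eq:duality} holds at $\tau=j\tau_0$.

Give each $j$ a color $c(j)=i\in\{1,2\}$ such that $Y_i\subset L_{j\tau_0}^\ps$. If $c(j)=c(j+b_i)=i$, then~\eqref{eq:duality} gives $Y_i\subset L_{j\tau_0}\cap L_{j\tau_0}^\ps$. This is impossible, since $Y_i$ is symplectic. So two integers of color $i$ never differ by $b_i$.

If $c(j)=1$, we obtain in turn $c(j+b_1)=2$, $c(j+b_1+b_2)=1$ and $c(j+b_2)=2$. The case $c(j)=2$ is symmetric. Hence adding either $b_1$ or $b_2$ always changes the color. Going from $0$ to $b_1b_2$ in steps of $b_1$, and then in steps of $b_2$, shows that $b_1\equiv b_2\pmod 2$. This is a contradiction.
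\end{proof}

\subsection{Eigenfunctions from almost commuting translations}

In the rest of this section, $\|s\|$ denotes the distance from a real number $s$ to $\Z$.

\begin{lemma}\label{lem:construct}
Fix $m\geq1$ and nonzero vectors $k_1,\dots,k_r\in2\Z^{2n}$. Suppose that for infinitely many even $N$ there are an integer $P\geq1$, a set $J\subset\{0,\dots,P-1\}$ and a map $c:J\to\{1,\dots,r\}$ with the following properties. First, $A^{mP}k_i\equiv k_i\pmod N$ for all $i$. Second, with $\omega_t=A^{mt}k_{c(t)}$, as $N\to\infty$,
\[
\frac{|J|}P\to1,\qquad\eta:=\max_{t\in J}\sum_{t'\in J}\Big\|\frac{\sigma(\omega_t,\omega_{t'})}{2N}\Big\|\to0 .
\]
Then $A$ has a semiclassical measure without full support.
\end{lemma}

\begin{proof}
1. Take $\theta=0$, and drop $N$ and $\theta$ from the notation. For $y\in2\Z^{2n}$, the operator $W(y)$ depends only on the class of $y$ in $\mathcal G=2\Z^{2n}/N\Z^{2n}$, by~\eqref{eq:weyl}. If $y\notin N\Z^{2n}$, then $W(y)$ is conjugate to a nontrivial multiple of itself and so has trace zero. Thus the $W(y)$, $y\in\mathcal G$, are orthonormal for the normalized Hilbert--Schmidt norm $\|\cdot\|_2$.

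Choose integers $R\to\infty$ with $R\eta\to0$. Let $\varphi$ be the law on $\mathcal G$ of $\sum_{t\in J}n_t\omega_t$, where the $n_t$ are independent and uniform on $\{1,\dots,R\}$. Set
\[
Q=\sum_{y\in\mathcal G}\varphi(y)^{1/2}W(y),\qquad\|Q\|_2=1 .
\]
Let $t\in J$. Translation by $\omega_t$ moves $\varphi$ by at most $2/R$ in $\ell^1$, so it moves $\varphi^{1/2}$ by at most $(2/R)^{1/2}$ in $\ell^2$. Also $\|\sigma(\omega_t,y)/2N\|\leq R\eta$ on the support of $\varphi$. By~\eqref{eq:weyl},
\begin{equation}\label{eq:folner}
\max_{t\in J}\|(W(\omega_t)-I)Q\|_2\leq(2/R)^{1/2}+2\pi R\eta\to0 .
\end{equation}

2. Consider the nonnegative, nonzero trigonometric polynomial
\[
a=\prod_{i=1}^r\prod_{j=0}^{m-1}|e_{A^{-j}k_i}-1|^2 .
\]
For each $i$ and $j$ in this product, \eqref{eq:weyl} gives $\op(a)=X(W(A^{-j}k_i)-I)+O(1/N)$ in operator norm, with $X$ uniformly bounded. Suppose that $s\equiv t\pmod P$ with $t\in J$, and that $0\leq j<m$. Taking $i=c(t)$, we get
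\[
M^{ms+j}\op(a)M^{-ms-j}=X'(W(\omega_t)-I)+O(1/N),
\]
with $X'$ uniformly bounded. By~\eqref{eq:folner} and $|J|/P\to1$, the time average
\[
\bar a=\lim_{T\to\infty}\frac1T\sum_{s=0}^{T-1}M^s\op(a)M^{-s}
\]
satisfies $\|\bar aQ\|_2\to0$ as $N\to\infty$.

3. The operator $\bar a$ is self-adjoint and commutes with $M$. So there is a normalized joint eigenvector $u_N$ whose $\bar a$-eigenvalue has modulus at most $\|\bar aQ\|_2$. Then $\langle\op(a)u_N,u_N\rangle=\langle\bar au_N,u_N\rangle\to0$. Any subsequential limit $\mu$ has $\int a\,d\mu=0$, so it is supported in the zero set of $a$.
\end{proof}

\begin{remark}\label{rem:isotropic}
Suppose that a power $A^m$ preserves a nonzero isotropic subspace $Y\subset\Q^{2n}$. Take $r=1$ and $k_1\in Y$, let $P$ be the order of $A^m$ modulo $N$, and let $J=\{0,\dots,P-1\}$. Then $\eta=0$, so $A$ has a semiclassical measure without full support. This is the obstruction found by Kelmer~\cite{Kel}.
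\end{remark}

\subsection{Short periods}

We now construct the sets $J$. The integers $N$ below generalize the short-period values used in~\cite{BdB,FNdB,Kim}.

\begin{proposition}\label{prop:planes}
Let $\lambda>1$ with $\lambda+\lambda^{-1}\in\Z$. Suppose that a power $A^m$ preserves mutually $\sigma$-orthogonal planes $Y_1,\dots,Y_r\subset\Q^{2n}$ and has eigenvalues $\lambda^{\pm a_i}$ on $Y_i$, with integers $a_i\geq1$. Assume that $r=3$, or that $r=2$ and $a_1,a_2$ have the same $2$-adic valuation. Then $A$ has a semiclassical measure without full support.
\end{proposition}

\begin{proof}
1. Put $a=a_1\cdots a_r$ and $b_i=a/a_i$. We claim that there is $\vartheta\in\Q$ with
\begin{equation}\label{eq:theta}
\sum_{i=1}^r\|b_i\vartheta\|\geq1 .
\end{equation}
Let $v_i$ be the $2$-adic valuation of $b_i$. If $v_i=v_j$ for some $i\neq j$, take $\vartheta=2^{-v_i-1}$. Otherwise $r=3$, and we may assume $v_1>v_2>v_3$. Start with $\vartheta=2^{-v_1-1}$, so that $\|b_1\vartheta\|=1/2$. Adding $2^{-v_j-1}$ to $\vartheta$ changes $b_j\vartheta$ by $1/2$ modulo $1$ and does not change $b_i\vartheta$ modulo $1$ for $i<j$. Doing this if necessary for $j=2$ and then $j=3$, we obtain $\|b_2\vartheta\|,\|b_3\vartheta\|\geq1/4$. This proves the claim.

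Let $q\geq2$ be the denominator of $\vartheta$. By~\eqref{eq:theta}, we can partition $\R/\Z$ into half-open arcs $I_1,\dots,I_r$, possibly empty, with $|I_i|\leq\|b_i\vartheta\|$. Then for integers $j,j'$,
\begin{equation}\label{eq:coloring}
j\vartheta,\,j'\vartheta\in I_i\quad\Longrightarrow\quad j-j'\not\equiv\pm b_i\pmod q .
\end{equation}

2. Define the integers
\[
x_t=\lambda^t+\lambda^{-t},\qquad y_t=\frac{\lambda^t-\lambda^{-t}}{\lambda-\lambda^{-1}},\qquad\Delta=(\lambda-\lambda^{-1})^2 .
\]
They satisfy
\begin{equation}\label{eq:lucas}
x_{t+s}-x_{t-s}=\Delta y_sy_t,\qquad y_{t+s}-y_{t-s}=x_ty_s .
\end{equation}
For a large integer $\kappa$, set
\[
T=a\kappa,\qquad P=2qT,\qquad N=2y_{qT}/y_T .
\]
Since $y_T$ divides $y_{qT}$, the number $N$ is an even integer, and $N\to\infty$ with $\kappa$. Constants $C$ below do not depend on $\kappa$ or $t$.

By~\eqref{eq:lucas}, both $x_t$ and $y_t$ are $P$-periodic modulo $y_{qT}$. For $|t|\leq qT$ we have $x_t/y_{qT}\leq C\lambda^{|t|-qT}$. Hence $\|x_t/y_{qT}\|\leq C\lambda^{-\dist(t,\,qT+P\Z)}$ for all $t$. Using~\eqref{eq:lucas} again,
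\begin{equation}\label{eq:small}
\Big\|\frac{2\Delta y_t}N\Big\|=\Big\|\frac{x_{t+T}-x_{t-T}}{y_{qT}}\Big\|\leq C\lambda^{-\dist(t,\,\pm T+qT\Z)} .
\end{equation}

3. Choose nonzero $k_i'\in Y_i\cap\Z^{2n}$, and put $k_i=2\Delta y_{a_i}k_i'$. The Cayley--Hamilton theorem on $Y_i$ gives
\[
A^{mt}k_i=2\Delta\big(y_{a_it}A^mk_i'-y_{a_i(t-1)}k_i'\big).
\]
Thus $A^{mP}k_i\equiv k_i\pmod N$. Moreover, $\sigma(k_i,A^{mt}k_i)/2N$ is a fixed integer multiple of $2\Delta y_{a_it}/N$. Since $T=a_ib_i\kappa$, the bound~\eqref{eq:small} implies
\begin{equation}\label{eq:commutator}
\Big\|\frac{\sigma(k_i,A^{mt}k_i)}{2N}\Big\|\leq C\lambda^{-\dist(t,\,\kappa(\pm b_i+q\Z))} .
\end{equation}

4. Let $J$ be the set of integers $0\leq t<P$ with $\dist(t,\kappa\Z)\geq\sqrt\kappa$, so that $|J|/P\to1$. For $t\in J$, put $c(t)=i$ if $\lfloor t/\kappa\rfloor\vartheta\in I_i$. If $c(t)\neq c(t')$, then $\sigma(\omega_t,\omega_{t'})=0$, because the planes are orthogonal. If $c(t)=c(t')=i$, then~\eqref{eq:coloring} shows that $t-t'$ is at distance at least $2\sqrt\kappa$ from $\kappa(\pm b_i+q\Z)$. By~\eqref{eq:commutator},
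\[
\eta\leq CP\lambda^{-2\sqrt\kappa}\to0 .
\]
Lemma~\ref{lem:construct} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:classification}}

Suppose first that some eigenvalue is a root of unity. Then $A$ is not hyperbolic, and a power of $A$ fixes a rational line. By Remark~\ref{rem:isotropic}, some semiclassical measure fails to have full support, in agreement with the theorem.

Otherwise, choose $m$ so that the eigenvalues of $A^m$ generate a torsion-free group. This group is infinite cyclic, with generator $\lambda$, and it is preserved by Galois conjugation. So every conjugate of $\lambda$ equals $\lambda^{\pm1}$. As $\lambda$ is an algebraic unit and not a root of unity, it is a real quadratic irrational with $\lambda+\lambda^{-1}\in\Z$. After doubling $m$ and possibly inverting $\lambda$, we may assume that $\lambda>1$. Thus $A$ is hyperbolic, and $A^m$ is reduced, with eigenvalues $\lambda^{\pm a_1},\dots,\lambda^{\pm a_n}$ for integers $a_i\geq1$.

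If $n=1$, full support follows from Theorem~\ref{thm:main}(2). If $n=2$ and $a_1,a_2$ have different $2$-adic valuations, then the characteristic polynomial of $A^m$ has two distinct irreducible quadratic factors. The corresponding planes are $\sigma$-orthogonal, hence symplectic. Proposition~\ref{prop:parity}, applied to $A^m$, gives full support.

In the remaining cases, either $n\geq3$, or $n=2$ and the valuations agree. By Remark~\ref{rem:isotropic}, we may assume that $A^m$ has no nonzero invariant isotropic subspace in $\Q^{2n}$. Every minimal nonzero invariant subspace is a plane, and it is then symplectic. Its symplectic complement is also invariant. By induction, $\Q^{2n}$ is the sum of $n$ mutually orthogonal invariant planes, and Proposition~\ref{prop:planes} applies to two or three of them.\qed

\begin{remark}\label{rem:four}
Let $A\in\Sp(4,\Z)$, and let $A^m$ be reduced. If $A^m$ has irreducible characteristic polynomial, then so do its powers, and Theorem~\ref{thm:main}(2) gives full support. If $A^m$ preserves a nonzero rational isotropic subspace, then full support can fail by Remark~\ref{rem:isotropic}. In all other cases $\Q^4=Y_1\oplus Y_2$, where $Y_1,Y_2$ are orthogonal symplectic planes on which $A^m$ is hyperbolic. If the two positive Lyapunov exponents are commensurable, Theorem~\ref{thm:classification} gives the answer.

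If they are incommensurable, then~\eqref{eq:factor} shows that a semiclassical measure without full support must have $L(z)=Y_1$ and $L(z)=Y_2$, each with probability exactly $1/2$. We do not know whether such a measure exists. The construction of Proposition~\ref{prop:planes} cannot produce one, because the period of such a matrix modulo $N$ grows faster than $\log N$~\cite{CRZ}.
\end{remark}

\end{document}
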